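\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tL}{\widetilde{\mathcal L}}
\newcommand{\tT}{\widetilde{\mathcal T}}
\newcommand{\tP}{\widetilde{\Pi}}
\newcommand{\vs}{\varsigma}
\newcommand{\one}{\mathbf{1}_{\mathcal W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
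\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Relative entropy for moving phase boundaries]{A relative entropy for moving phase boundaries in multi-dimensional elastodynamics, with applications to the zero-capillarity limit and weak-strong uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider elastodynamics with a non-convex stored energy, in any space dimension, and a piecewise smooth solution containing a curved, propagating phase boundary that obeys the Maxwell kinetic relation. We augment the system with the balance of configurational momentum and the transport of null-Lagrangians, and construct a relative entropy that vanishes on both phases along the interface. Under a polyconvexity hypothesis in the frame of the interface, we prove that finite-energy solutions of strain-gradient elasticity with convergent data converge to the sharp interface solution, with a rate, as the capillarity tends to zero. We also prove that the sharp interface solution is unique and stable in a class of finite-energy weak solutions. No smallness, bounded variation, trace property or interface structure is required of the competing solutions. The hypotheses are verified for propagating twins in frame-indifferent two-well materials.
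\end{abstract}

\maketitle

\section{Introduction}

For a system of conservation laws
\[
\del_t U+\del_k f_k(U)=0
\]
with a strictly convex entropy, the relative entropy method of Dafermos \cite{Daf79} and DiPerna \cite{DiP79} shows that a Lipschitz solution is unique and stable among entropy weak solutions. It also identifies that solution as the limit of approximating theories. In the dynamics of phase transitions in solids, both premises fail: the energy has several wells, and the solutions of interest jump from one well to another across a moving surface. The purpose of this article is to develop a relative entropy for such solutions in several space dimensions.

Consider a motion $y(t,x)\in\R^m$, $x\in\R^d$, with velocity $v=\del_ty$ and deformation gradient $F=\nabla y$, governed by
\begin{equation}\label{cap}
\del_t^2y=\dv W_F(\nabla y)-\eps^2\Delta^2y .
\end{equation}
The stored energy $W$ is not rank-one convex. For $\eps>0$, \eqref{cap} is the Hamiltonian system of strain-gradient elasticity, in which phases are separated by layers of width $\eps$. For $\eps=0$ it is the system of elastodynamics,
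\begin{equation}\label{elas}
\del_t^2y=\dv W_F(\nabla y),
\end{equation}
which is then of mixed hyperbolic-elliptic type. A subsonic phase boundary is undercompressive, and the Rankine--Hugoniot conditions and the entropy inequality do not determine its motion \cite{James}. One has to add a kinetic relation \cite{AK,Tru}, or derive it from a regularization \cite{Slem,Tru}. The relation formally selected by \eqref{cap} is the Maxwell relation
\begin{equation}\label{maxwell}
[W]-\langle W_F\rangle:[F]=0,
\end{equation}
where $[\cdot]$ is the jump and $\langle\cdot\rangle$ the mean of the two traces. It states that the interface dissipates no energy, and such a phase boundary is called reversible.

Given a piecewise smooth solution $\bar y$ of \eqref{elas} with a reversible phase boundary, two questions arise: (i) do the solutions of \eqref{cap} converge to $\bar y$ whenever their data do, and (ii) is $\bar y$ unique among weak solutions? Since \eqref{cap} has no dissipation, its energy does not prevent oscillations, nucleation, or the splitting of the interface into a fine mixture.

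In one space dimension there is a theory of kinetic relations for solutions of bounded variation, see \cite{LeF}. In several dimensions the available results rest on normal modes. Benzoni-Gavage \cite{BG} showed that reversible liquid-vapour interfaces carry surface waves and are only weakly stable; piecewise smooth solutions near them were constructed in two dimensions by Coulombel and Secchi \cite{CS}. For elastic materials, Freist\"uhler and Plaza \cite{FP} derived the Lopatinski determinant of a planar phase boundary; see \cite{FMPV} for recent work on Hadamard materials. These works concern smooth perturbations of a single front. On the side of relative entropy, convexity has been relaxed to polyconvexity \cite{Ball} by adjoining the conservation laws of the minors \cite{Qin,DST01,LT,DST12,CGT}, and to quasiconvexity in \cite{KS}, always for a reference solution without discontinuities. Non-convex energies with capillarity are treated in \cite{Gie,GT} for fixed capillarity, while the zero-capillarity limit in \cite{GT} requires a convex energy. Extremal shocks in one dimension are handled by shifting the front, for competitors with strong traces \cite{LV,KV}.

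Here we answer both questions affirmatively, in every dimension and for as long as $\bar y$ exists. We assume that $W_{FF}$ is bounded, that the normal speed of the interface does not vanish, and that $W$ satisfies the polyconvexity conditions (H1), (H2) of Section \ref{sec2} at the states of $\bar y$. Every family of finite-energy solutions of \eqref{cap} whose data converge in the energy norm, with vanishing capillary energy, converges to $\bar y$. For mollified data,
\[
\sup_{0\le t\le T}\Big(\|\del_ty^\eps-\del_t\bar y\|_{L^2}+\|\nabla y^\eps-\nabla\bar y\|_{L^2}\Big)\le C\eps^{1/4}.
\]
The same argument gives uniqueness and stability of $\bar y$ among finite-energy weak solutions of \eqref{elas} that satisfy a weak form of the Maxwell relation, in which fast dissipative shocks are allowed. To our knowledge, neither statement was previously known.

The proof has three ingredients. First, we add to the energy the configurational momentum of Eshelby \cite{Esh}, multiplied by a velocity field determined by the jumps of $\bar y$, and a combination of minors as in \cite{LT,DST12,CGT}. On the interface, the resulting relative entropy has two zeros, one for each phase. Second, we correct the multipliers so that the entropy production also vanishes to second order at the opposite phase. The correction charges the opposite phase in proportion to its distance from the interface, which produces a weighted volume of the type used in \cite{FH} for two-phase fluids. Third, the correction involves a scalar field $b(t,x)$ that plays the role of the shift in \cite{LV,KV}. We obtain it by Lipschitz truncation \cite{AF} of one component of $y-\bar y$, so no front of $y$ is ever located.

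The plan of the article is the following. In Section \ref{sec2} we list the balance laws of the augmented system and state the hypotheses. In Section \ref{sec3} we derive the relative entropy identity and prove the cancellation at the opposite phase. The zero-capillarity limit is the subject of Section \ref{sec4}, and weak-strong uniqueness that of Section \ref{sec5}. In Section \ref{sec6} we construct solutions with curved interfaces that satisfy the hypotheses, for frame-indifferent energies. Appendix \ref{AppA} contains the pointwise bounds and the construction of $b$.

\section{Reversible phase boundaries and the augmented system}\label{sec2}

Let $d,m\ge1$ and $\Td=\R^d/\mathbb Z^d$. All motions are of the form $F_0x$ plus a periodic function, with one fixed matrix $F_0$, and function spaces refer to the periodic part. Spatial integrals are over $\Td$, and $\|\cdot\|$ is the norm of $L^2(\Td)$. We assume throughout that
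\begin{equation}\label{growth}
W\in C^\infty(\R^{m\times d}),\qquad \sup|W_{FF}|<\infty .
\end{equation}
Set $W(F|\bar F)=W(F)-W(\bar F)-W_F(\bar F):(F-\bar F)$, and define $W_F(F|\bar F)$ in the same way. For $\bar F$ in a bounded set,
\begin{equation}\label{quad}
|W(F|\bar F)|+|W_F(F|\bar F)|\le C|F-\bar F|^2 .
\end{equation}
Note that $W_F(\bar F+G|\bar F)$ is the derivative of $W(\bar F+G|\bar F)$ with respect to $\bar F$.

The indices $\mu,\lambda$ run over $0,\dots,d$, with $x^0=t$, and $k,l$ run over $1,\dots,d$. We write $D=(\del_t,\nabla)$, and $\del_X=X^\mu\del_\mu$ for a space-time vector field $X$. For $P=(P_\mu)=(v,F)$ define
\[
\cL(P)=\tfrac12|v|^2-W(F),\qquad \Pi^\mu=\frac{\del\cL}{\del P_\mu},\qquad
\cT^\mu_\lambda=P_\lambda\cdot\Pi^\mu-\delta^\mu_\lambda\cL .
\]

\subsection*{The balance laws}
Let $\eps>0$. The map $y\mapsto\dv W_F(\nabla y)$ is globally Lipschitz from $H^1$ to $H^{-1}$, and has linear growth from $H^2$ to $L^2$. For data in $H^2\times L^2$, the Picard iterates for \eqref{cap} therefore converge in $H^1\times H^{-1}$ and stay bounded in $H^2\times L^2$ on every bounded time interval. The limit solves a linear plate equation with a force in $L^\infty_tL^2_x$. Hence \eqref{cap} has a unique global solution $y\in C(H^2)\cap C^1(L^2)$, which we call the finite-energy solution.

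Mollify the equation in $x$, multiply by $\del_ty$ or by $Z^k\del_ky-Y$, and remove the mollification. The first multiplier shows that the energy
\[
E(t)=\int\tfrac12|v|^2+W(F)+\tfrac{\eps^2}2|\Delta y|^2\,dx
\]
is constant. The second gives the balance of configurational and linear momentum,
\begin{equation}\label{balance}
\Big[\int\cT^0_kZ^k-\Pi^0\cdot Y\,dx\Big]_{t=0}^{t=\tau}
=\int_0^\tau\!\!\int\cT^\mu_k\del_\mu Z^k-\Pi^\mu\cdot\del_\mu Y+\cC\,dx\,dt,
\end{equation}
\begin{equation}\label{defC}
\cC=\eps^2\Delta y\cdot\big(\Delta Y-\Delta Z^k\,\del_ky-2\del_lZ^k\,\del_l\del_ky\big)+\tfrac{\eps^2}{2}|\Delta y|^2\del_kZ^k ,
\end{equation}
for all Lipschitz $Z^k$, $Y$ with bounded second spatial derivatives.

Let $\cN$ be the space of linear combinations of $2\times2$ minors of $m\times d$ matrices. Its elements are null-Lagrangians, so $\dv N_F(\nabla u)=0$. Let $N(t,x,\cdot)\in\cN$ have smooth coefficients. The transport identities for minors \cite{Qin,DST01} take the form
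\begin{equation}\label{minors}
\Big[\int N(\nabla u)\,dx\Big]_{t=0}^{t=\tau}=\int_0^\tau\!\!\int M(Du)\,dx\,dt,\qquad
M(Q):=(\del_tN)(Q')-Q_0\cdot(\dv N_F)(Q'),
\end{equation}
where $Q=(Q_0,Q')$ and the derivatives in $M$ act on the coefficients only. By mollification in $x$, this holds for every $u\in L^\infty(H^1)\cap W^{1,\infty}(L^2)$. Each $N\in\cN$ vanishes on matrices of rank one, whence
\begin{equation}\label{rankone}
N_F(a\otimes\xi)\,\xi=0,\qquad N_F(a\otimes\xi)^Ta=0 .
\end{equation}
Consequently the quadratic form $M$ vanishes on space-time matrices of rank one.

\subsection*{The sharp interface solution}
\begin{definition}\label{defstrong}
A continuous motion $\bar y$ is a solution with a propagating reversible phase boundary if there are smooth motions $y_\pm$ and a smooth function $s$ on $[0,T]\times\Td$ such that:
\begin{enumerate}
\item on $\{\pm s\ge0\}$ we have $\bar y=y_\pm$, and $y_\pm$ solves \eqref{elas};
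\item on $\Gamma=\{s=0\}$ we have $\nabla s\ne0$, $\del_ts\neq0$ and $[F]\ne0$;
\item on $\Gamma$ the Rankine--Hugoniot condition $[\Pi^\mu]\del_\mu s=0$ and the relation \eqref{maxwell} hold.
\end{enumerate}
\end{definition}

Bars denote quantities evaluated along $\bar y$, and $F_\pm=\nabla y_\pm$. We introduce the smooth functions
\[
a=\frac{y_+-y_-}{s},\quad y_c=\frac{y_++y_-}2,\quad n=Ds,\quad
\pi^\mu=\Pi^\mu(Dy_+)-\Pi^\mu(Dy_-),\quad \beta=|a|^2\del_ts,
\]
and, near $\Gamma$, the vector field $\nu=(0,\nabla s/|\nabla s|^2)$. Then
\begin{equation}\label{kink}
\bar y=y_c+\tfrac12a|s|,\qquad [P]=a\otimes n\quad\text{on }\Gamma .
\end{equation}
A direct computation using the Rankine--Hugoniot condition gives
\begin{equation}\label{jumpT}
[\cT^\mu_\lambda]n_\mu=\big(\Pi^\mu(Dy_\pm)\cdot[P_\mu]-[\cL]\big)n_\lambda=\big([W]-\langle W_F\rangle:[F]\big)n_\lambda ,
\end{equation}
see also \cite{GrT26}. Thus $\del_\mu\bar\Pi^\mu=0$ and $\del_\mu\bar\cT^\mu_\lambda=0$ in distributions.

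On $\Gamma$ we define the velocity
\begin{equation}\label{defV}
V=-\frac{[W_F]^T[v]}{|[v]|^2},\qquad X=(1,V).
\end{equation}
Since $[v]=a\,\del_ts$, we have
\begin{equation}\label{api}
a\cdot\pi^\mu=\beta X^\mu,\qquad \pi^\mu n_\mu=0,\qquad X^\mu n_\mu=0,\qquad\beta\ne0\qquad\text{on }\Gamma .
\end{equation}
So $X$ is tangent to $\Gamma$, the normal component of $V$ is the speed of the interface, and $[F]V=-[v]$. Formula \eqref{defV} singles out a tangential component as well. It is a dynamic counterpart of the relation $[W_F]^Ta=0$ found in \cite{GrT11} for stable static interfaces.

We place the following hypotheses, in which $N$ and $c_0$ may depend on the point.
\begin{itemize}
\item[(H1)] At each point outside $\Gamma$ there are $N\in\cN$ and $c_0>0$ such that, for all $F$,
\[
W(F|\bar F)+N(F-\bar F)\ge c_0|F-\bar F|^2 .
\]
\item[(H2)] At each point of $\Gamma$ there are $N\in\cN$ and $c_0>0$ such that, for all $F$,
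\[
\Phi(F):=W(F|F_+)-\tfrac12|(F-F_+)V|^2+N(F-F_+)\ge c_0\min_\pm|F-F_\pm|^2 .
\]
\end{itemize}
Hypothesis (H1) is strict polyconvexity of $W$ at the states of $\bar y$. Hypothesis (H2) says that a single null-Lagrangian supports the energy in the moving frame, $W(F)-\frac12|FV|^2$, at both phases. By \eqref{maxwell} and \eqref{jumpT} we always have $\Phi(F_-)=0$. Under (H2), $\Phi$ therefore vanishes with its gradient at $F_-$. It follows that $\Phi$ is unchanged if $F_+$ is replaced by $F_-$ in its definition, because the two expressions differ by an affine function.

\begin{lemma}\label{lemN}
Hypothesis {\rm(H1)} persists under small perturbations of $\bar F$. Hypothesis {\rm(H2)} persists under small perturbations of $(F_\pm,a,n)$ that respect the jump conditions. One can choose $N=N_1$ in {\rm(H1)} smooth outside $\Gamma$ and $N=N_2$ in {\rm(H2)} smooth on $\Gamma$, with $c_0$ locally uniform.
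\end{lemma}

\begin{proof}
The claim for (H1) follows from \eqref{quad}, keeping $N$ fixed. For (H2), keep $N$ fixed at first, and consider at the perturbed state
\[
G:=\Phi_F(F_-)=-[W_F]-[v]\otimes V-N_F(a\otimes\nabla s).
\]
This matrix is small, and $G\nabla s=0$, $G^Ta=0$ by \eqref{api} and \eqref{rankone}. The form
\[
N^G(F)=|a|^{-2}a_i\,\nu^k\,G_{jl}\,(F_{ik}F_{jl}-F_{jk}F_{il})
\]
belongs to $\cN$ and satisfies $N^G_F(a\otimes\nabla s)=G$. After replacing $N$ by $N+N^G$, the function $\Phi$ vanishes with its gradient at both $F_\pm$. It differs from the unperturbed one by a term that is small in $C^2_{\rm loc}$ and bounded by $o(1)(1+|F|^2)$. Hence its Hessian stays positive near $F_\pm$, and it stays above a multiple of $1+|F|^2$ elsewhere. This proves (H2), with a local choice of $N$ that is smooth. Both inequalities are affine in $N$, so a partition of unity completes the proof.
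\end{proof}

We extend $N_2$ smoothly to a neighbourhood of $\Gamma$. The function $s$ can be multiplied by any positive factor, and we use this freedom next.

\begin{lemma}\label{lemnorm}
The function $s$ and a smooth extension of $X=(1,V)$ to $[0,T]\times\Td$ can be chosen so that
\begin{equation}\label{norm}
\del_Xs=0\quad\text{near }\Gamma,\qquad \del_X\beta+\beta\dv X=0\quad\text{on }\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Extend $V$ smoothly, and replace $X$ by $X-(\del_Xs)\nu$ near $\Gamma$. This gives the first property and leaves $X$ unchanged on $\Gamma$. Now let $\hat s=e^\phi s$ and $\hat X=X-\hat s(\del_X\phi)\hat\nu$, where hats refer to $\hat s$. Then $\del_{\hat X}\hat s=0$ near $\Gamma$. On $\Gamma$ we have $\hat X=X$, $\hat\beta=e^{-\phi}\beta$ and $\dv\hat X=\dv X-\del_X\phi$. The second property becomes
\[
2\del_X\phi=\del_X\log|\beta|+\dv X .
\]
We solve this along the integral curves of $X$ in $\Gamma$, with $\phi=0$ at $t=0$, and extend $\phi$ smoothly.
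\end{proof}

We fix these choices. We also fix $r_0>0$ so small that on $U=\{|s|\le r_0\}$ we have $\del_Xs=0$ and $\beta\ne0$, both $\nu$ and $N_2$ are defined, and the flow of $\nu$ identifies $U$ with $\Gamma\times[-r_0,r_0]$.

\section{The relative entropy identity}\label{sec3}

Let $y$ be a finite-energy solution of \eqref{cap}. Put $u=y-\bar y$ and $Q=Du=(Q_0,Q')$, and define the relative quantities
\begin{align*}
\tL(Q)&=\cL(\bar P+Q)-\cL(\bar P)-\bar\Pi^\mu\cdot Q_\mu=\tfrac12|Q_0|^2-W(F|\bar F),\\
\tP^\mu&=\Pi^\mu-\bar\Pi^\mu=\frac{\del\tL}{\del Q_\mu},\qquad\quad
\tT^\mu_\lambda=Q_\lambda\cdot\tP^\mu-\delta^\mu_\lambda\tL .
\end{align*}
They satisfy
\begin{equation}\label{Tsplit}
\tT^\mu_\lambda=\cT^\mu_\lambda-\bar\cT^\mu_\lambda-\bar P_\lambda\cdot\tP^\mu-Q_\lambda\cdot\bar\Pi^\mu+\delta^\mu_\lambda\,\bar\Pi\cdot Q .
\end{equation}
Here and below we abbreviate contractions, as in $\bar\Pi\cdot Q=\bar\Pi^\mu\cdot Q_\mu$, $Q\nu=Q_\mu\nu^\mu$ and $\tP n=\tP^\mu n_\mu$. Set
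\[
\vs=\sgn s,\qquad q_*=-\vs n,\qquad Q_*=a\otimes q_* .
\]
At a point of $\Gamma$, approached from either side, $P^\sharp:=\bar P+Q_*$ is the trace of $D\bar y$ from the opposite side. By \eqref{jumpT} and \eqref{api},
\begin{equation}\label{atwell}
\tL(Q_*)=0,\qquad\tP^\mu(Q_*)=-\vs\pi^\mu,\qquad\tT^\mu_\lambda(Q_*)=\beta X^\mu n_\lambda\qquad\text{on }\Gamma .
\end{equation}

\subsection*{The multipliers}
Let $K>0$ and $0<r<r_0$ be constants, to be chosen in Lemma \ref{lemA1}. Put $\kappa=K\sgn\beta$, which is locally constant on $U$. Let $\chi=\chi(s)$ be a smooth cut-off with $0\le\chi\le1$, equal to $1$ for $|s|\le r/2$ and to $0$ for $|s|\ge r$. Set
\[
N=(1-\chi)N_1+\chi N_2,
\]
and let $M$ be the corresponding form in \eqref{minors}. Since $M$ vanishes on matrices of rank one, the vectors $g^\mu=\frac{\del M}{\del Q_\mu}(a\otimes n)$ satisfy $g^\mu n_\mu=0$ and $a\cdot g^\mu=0$. Define
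\begin{equation}\label{defp}
p^\lambda=g^\lambda-\del_X\pi^\lambda+\pi^\mu\del_\mu X^\lambda-\pi^\lambda\dv X .
\end{equation}
Differentiating $\del_Xs=0$ gives
\begin{equation}\label{dn}
n_\lambda\del_\mu X^\lambda=-\del_Xn_\mu .
\end{equation}
As $X$ is tangent to $\Gamma$, we may differentiate \eqref{api} along $X$. Together with \eqref{dn} and \eqref{norm}, this yields on $\Gamma$
\begin{equation}\label{propp}
\begin{aligned}
p^\lambda n_\lambda&=-\del_X(\pi^\lambda n_\lambda)=0,\\
a\cdot p^\lambda&=\del_Xa\cdot\pi^\lambda-(\del_X\beta+\beta\dv X)X^\lambda=\del_Xa\cdot\pi^\lambda .
\end{aligned}
\end{equation}

Let now $b$ be any Lipschitz function on $[0,T]\times\Td$ such that
\[
h:=|s|+2b
\]
has bounded second spatial derivatives. We define
\begin{equation}\label{mult}
\begin{aligned}
Z&=(1-\chi)(1,0)+\chi\,(X+\kappa h\nu), &\qquad \ell&=\del_Xa+\kappa h\,\del_\nu a-\kappa\vs a,\\
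B^{\mu\lambda}&=\gamma^\mu\nu^\lambda-\gamma^\lambda\nu^\mu, & \gamma^\mu&=p^\mu+\kappa\vs\pi^\mu .
\end{aligned}
\end{equation}
Note that $Z^0=1$. The relative entropy is
\begin{equation}\label{defI}
\cI(t)=\int J^0+N(Q')+\tfrac{\eps^2}2|\Delta y|^2\,dx,\qquad
J^\mu=\tT^\mu_\lambda Z^\lambda+\chi b\,\big(B^{\mu\lambda}\cdot Q_\lambda-\ell\cdot\tP^\mu\big).
\end{equation}

\subsection*{The identity}
By \eqref{Tsplit},
\begin{equation}\label{Jsplit}
J^\mu=(\cT^\mu_\lambda-\bar\cT^\mu_\lambda)Z^\lambda-Y\cdot\tP^\mu+\Omega^{\mu\lambda}\cdot Q_\lambda,
\end{equation}
where
\[
Y=\del_Z\bar y+\chi b\,\ell,\qquad
\Omega^{\mu\lambda}=Z^\mu\bar\Pi^\lambda-Z^\lambda\bar\Pi^\mu+\chi b\,B^{\mu\lambda}.
\]
The discontinuous terms in $\ell$ and $B$ are chosen so that no measure on $\Gamma$ appears when these fields are differentiated. Indeed, for $|s|\le r/2$ we have $\del_Zs=\kappa h$, and \eqref{kink} gives
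\[
Y=\del_Zy_c+\tfrac12h\,\del_Za+\tfrac12\kappa s\,a .
\]
Hence $Y$ and $Z$ are smooth functions of $(t,x,h)$ everywhere, and they are admissible in \eqref{balance}. Moreover $h=2b$ on $\Gamma$, so that
\[
[\Omega^{\mu\lambda}]=X^\mu\pi^\lambda-X^\lambda\pi^\mu,\qquad n_\mu[\Omega^{\mu\lambda}]=0 .
\]
The distribution $\del_\mu\Omega^{\mu\lambda}$ is therefore a bounded function. Since $\Omega$ is antisymmetric, mollifying $u$ in $x$ shows that
\begin{equation}\label{Omega}
\Big[\int\Omega^{0k}\cdot\del_ku\,dx\Big]_{t=0}^{t=\tau}=\int_0^\tau\!\!\int\del_\mu\Omega^{\mu\lambda}\cdot\del_\lambda u\,dx\,dt .
\end{equation}

We add \eqref{balance}, \eqref{minors}, \eqref{Omega} and the conservation of energy, and subtract the balance laws of $\bar y$. The result is the relative entropy identity
\begin{equation}\label{identity}
\cI(\tau)-\cI(0)=\int_0^\tau\!\!\int R+\cC\,dx\,dt,
\end{equation}
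with $R=(\cT^\mu_\lambda-\bar\cT^\mu_\lambda)\del_\mu Z^\lambda-\del_\mu Y\cdot\tP^\mu+\del_\mu\Omega^{\mu\lambda}\cdot Q_\lambda+M(Q)$. Outside $\Gamma$ we use \eqref{Tsplit}, $\del_\mu\bar P_\lambda=\del_\lambda\bar P_\mu$ and $\del_\mu\bar\Pi^\mu=0$ to rewrite this as
\begin{equation}\label{defR}
\begin{aligned}
R={}&\tT^\mu_\lambda\del_\mu Z^\lambda-\del_Z\bar P\cdot\tP+\del_Z\bar\Pi\cdot Q+M(Q)\\
&+\del_\mu(\chi bB^{\mu\lambda})\cdot Q_\lambda-\del_\mu(\chi b\,\ell)\cdot\tP^\mu .
\end{aligned}
\end{equation}
The second and third terms add up to $\del_Z\bar F:W_F(F|\bar F)$. Writing $q=Db$ and $Dh=\vs n+2q$, we regard $R$ as a function of the independent variables $(t,x,b,q,Q)$, and $J^\mu$ as a function of $(t,x,b,Q)$. Both are smooth up to $\Gamma$ from each side.

As usual, $R$ is quadratic near $(b,q,Q)=0$. The next lemma says that on $\Gamma$ it is also quadratic near the opposite phase.

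\begin{lemma}\label{lemkey}
At every point of $\Gamma$, from either side, and for $b=0$:
\begin{enumerate}
\item $\del J^\mu/\del b$ vanishes at $Q=Q_*$;
\item $R$ and its first derivatives in $(q,Q)$ vanish at $(q_*,Q_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At such a point $h=0$, $Z=X$ and $\del_\mu Z^\lambda=\del_\mu X^\lambda+\kappa(\vs n_\mu+2q_\mu)\nu^\lambda$. Therefore
\begin{align*}
A^\mu(Q):=\frac{\del J^\mu}{\del b}&=2\kappa\tT^\mu_\lambda\nu^\lambda-(\del_Xa-\kappa\vs a)\cdot\tP^\mu+\gamma^\mu\cdot Q\nu-\nu^\mu\,\gamma\cdot Q,\\
R&=\tT^\mu_\lambda\del_\mu X^\lambda-\del_X\bar P\cdot\tP+\del_X\bar\Pi\cdot Q+M(Q)+\kappa\vs\, n_\mu\tT^\mu_\lambda\nu^\lambda+q_\mu A^\mu(Q).
\end{align*}
We have $Q_*\nu=-\vs a$ and $\gamma^\mu n_\mu=0$. By \eqref{atwell}, \eqref{api} and \eqref{propp},
\[
A^\mu(Q_*)=2\kappa\beta X^\mu+\vs\,\del_Xa\cdot\pi^\mu-\kappa\beta X^\mu-\vs\, a\cdot p^\mu-\kappa\beta X^\mu=0 .
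\]
This proves (1), and also that $\del R/\del q$ vanishes at $Q_*$.

Setting $q=q_*$, we find $R=R_0(Q)+\kappa R_1(Q)$ with
\begin{align*}
R_0&=\tP^\mu\cdot\big(Q_\lambda\del_\mu X^\lambda-\del_X\bar P_\mu+\vs\,n_\mu\del_Xa\big)-\tL\dv X+(\del_X\bar\Pi+\vs p)\cdot Q+M(Q),\\
R_1&=-\vs\,(Q\nu+\vs a)\cdot\tP n+\vs\,\big(\tL+\vs\,\pi\cdot Q\big).
\end{align*}
In the first term of $R_1$ both factors vanish at $Q_*$. The second term vanishes there with its gradient, by \eqref{atwell} and $\pi\cdot Q_*=0$.

It remains to treat $R_0$. By \eqref{dn}, the expression in the first parenthesis equals $-\del_XP^\sharp_\mu$ at $Q=Q_*$. Since $p\cdot Q_*=0$ and $M(Q_*)=0$,
\[
R_0(Q_*)=\vs\,\pi\cdot\del_XP^\sharp+\del_X\bar\Pi\cdot Q_*
=-\del_X\Big(\cL(P^\sharp)-\cL(\bar P)-\bar\Pi\cdot(P^\sharp-\bar P)\Big).
\]
This is zero, because the function being differentiated vanishes on $\Gamma$ by \eqref{atwell}. Finally, $\Pi(P^\sharp)=\bar\Pi-\vs\pi$ on $\Gamma$, and so
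\begin{align*}
\frac{\del R_0}{\del Q_\lambda}(Q_*)
&=-\del_X\big(\Pi^\lambda(P^\sharp)\big)-\vs\pi^\mu\del_\mu X^\lambda+\vs\pi^\lambda\dv X+\del_X\bar\Pi^\lambda+\vs p^\lambda-\vs g^\lambda\\
&=\vs\big(\del_X\pi^\lambda-\pi^\mu\del_\mu X^\lambda+\pi^\lambda\dv X+p^\lambda-g^\lambda\big)=0
\end{align*}
by \eqref{defp}.
\end{proof}

\section{Convergence from strain-gradient elasticity to the sharp interface solution}\label{sec4}

We first specify how the distance between $y$ and $\bar y$ is measured. Let
\[
\cW=\{(t,x)\in U:\ |Q-Q_*|<|Q|\}
\]
be the set where $y$ is closer to the phase opposite to that of $\bar y$. It is only a measurable set. Define
\begin{equation}\label{defE}
\rho=|Q-\one Q_*|,\qquad e=\rho^2+|s|\one,\qquad\cE(t)=\int e+\eps^2|\Delta y|^2\,dx .
\end{equation}
On $\cW$ we have $|Q|\ge\max(\rho,|Q_*|/2)$. Also, for a measurable set $A\subset\R$,
\begin{equation}\label{bath}
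|A|^2\le4\int_A|s|\,ds .
\end{equation}
Applying this along the flow lines of $\nu$, we see that
\begin{equation}\label{equiv}
e\le C|Q|^2,\qquad \|Du(t)\|^2\le C\big(\cE(t)+\cE(t)^{1/2}\big).
\end{equation}

\begin{theorem}\label{thmcap}
Let $W$ satisfy \eqref{growth}, and let $\bar y$ be a solution on $[0,T]$ with a propagating reversible phase boundary that satisfies {\rm(H1)} and {\rm(H2)}. There are $\eps_0>0$ and $C$, depending only on $W$, $\bar y$ and $T$, such that for $0<\eps\le\eps_0$ every finite-energy solution $y^\eps$ of \eqref{cap} satisfies
\begin{equation}\label{stab}
\cE(t)+\|(y^\eps-\bar y)(t)\|^2\le C\Big(\cE(0)+\|(y^\eps-\bar y)(0)\|^2+\eps^2\Big),\qquad 0\le t\le T .
\end{equation}
In particular, if
\[
\|(y^\eps-\bar y)(0)\|_{H^1}+\|\del_t(y^\eps-\bar y)(0)\|+\eps\|\Delta y^\eps(0)\|\to0\qquad\text{as }\eps\to0,
\]
then $y^\eps\to\bar y$ in $C([0,T];H^1)\cap C^1([0,T];L^2)$. If $y^\eps(0)$ is the mollification of $\bar y(0)$ at scale $\eps$ and $\del_ty^\eps(0)=\del_t\bar y(0)$, then
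\begin{equation}\label{rate}
\sup_{[0,T]}\|y^\eps-\bar y\|\le C\eps^{1/2},\qquad\sup_{[0,T]}\|Dy^\eps-D\bar y\|\le C\eps^{1/4}.
\end{equation}
\end{theorem}

\begin{proof}
Write $y=y^\eps$, and fix $K$ and $r$ as in Lemma \ref{lemA1}. Let $\Lambda$ be large, assume $\eps\le1/\Lambda$, and set
\[
w(t)=\exp(-\Lambda t),\qquad S=\int_0^Tw\,\cE\,dt<\infty,\qquad S_0=\cE(0)+\|u(0)\|^2+\eps^2 .
\]
Until $\Lambda$ is fixed, all constants are independent of it. Let $b$ be the function given by Lemma \ref{lemA2}, and let $\cB$ be the quantity defined in \eqref{defB}. Then $|b|\le L/\Lambda\le1$, and
\begin{equation}\label{Bbound}
\cB+\Lambda\sup_tw(t)\|b(t)\|^2\le CS+C\Lambda S_0 .
\end{equation}

We have $|b|(\rho+e+|b|)\le C(e/\Lambda+\Lambda b^2)$. Hence, for $\Lambda$ large, \eqref{b1} and \eqref{b2} give
\begin{equation}\label{Ibound}
c\,\cE(t)-C\Lambda\|b(t)\|^2\le\cI(t)\le C\cE(t)+C\Lambda\|b(t)\|^2,\qquad c>0 .
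\end{equation}

Next we estimate the right-hand side of \eqref{identity}. Since $Y$ and $Z$ are smooth functions of $(t,x,h)$, and $h$, $Dh$ are bounded, we have $|\nabla Z|\le C$ and $|\nabla^2Y|+|\nabla^2Z|\le C(1+|\nabla^2h|)$. Using also $|\nabla y|\le C(1+\rho)$ and $\eps|\nabla^2h|\le L$ in \eqref{defC}, we get
\[
|\cC|\le C\big(\eps^2|\nabla^2y|^2+\eps^2|\nabla^2h|^2+\rho^2+\eps^2\big).
\]
On the torus $\|\nabla^2y\|=\|\Delta y\|$. The term $R$ is bounded by \eqref{b3} and Lemma \ref{lemA3}. Altogether, the function $\mathcal R(t)=\int|R|+|\cC|\,dx$ satisfies
\begin{equation}\label{Rbound}
\int_0^Tw\,\mathcal R\,dt\le C(S+\cB+\eps^2),
\end{equation}
while \eqref{identity} implies
\begin{equation}\label{ineq}
\cI(\tau)\le\cI(0)+\int_0^\tau\mathcal R\,dt .
\end{equation}

Multiply \eqref{ineq} by $\Lambda w(\tau)$ and integrate over $(0,T)$. This gives
\[
\Lambda\int_0^Tw\,\cI\,dt\le|\cI(0)|+\int_0^Tw\,\mathcal R\,dt .
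\]
Inserting \eqref{Bbound}, \eqref{Ibound} and \eqref{Rbound}, we obtain
\[
c\Lambda S\le CS+C\Lambda S_0 .
\]
We now fix $\Lambda\ge2C/c$ and put $\eps_0=1/\Lambda$. Then $S\le CS_0$, and the left-hand sides of \eqref{Bbound} and \eqref{Rbound} are also bounded by $CS_0$. Returning to \eqref{ineq} and \eqref{Ibound}, we conclude that $\cE(\tau)\le CS_0$. The bound on $\|u(\tau)\|^2$ follows from \eqref{ubound}. This proves \eqref{stab}.

The convergence statement follows from \eqref{stab} and \eqref{equiv}. For mollified data we have $\|u(0)\|_{H^1}^2+\eps^2\|\Delta y(0)\|^2\le C\eps$, because $\nabla\bar y(0)$ is piecewise smooth. This gives \eqref{rate}.
\end{proof}

\begin{remark}\rm
The data in Theorem \ref{thmcap} need not resemble a traveling wave of \eqref{cap}, and no spectral information on such waves is used. They may contain a diverging number of transition layers. The proof does use $\del_ts\ne0$ and the relation \eqref{maxwell}; it does not cover interfaces that come to rest, or dissipative kinetic relations for $\bar y$.
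\end{remark}

\section{Uniqueness of the sharp interface solution in the class of admissible weak solutions}\label{sec5}

We turn to $\eps=0$. Some form of the kinetic relation must be imposed on the competing solutions, since uniqueness fails under the entropy inequality alone \cite{James,AK}. Formula \eqref{jumpT} provides a formulation that makes sense at the level of finite energy.

\begin{definition}\label{defweak}
Let $c_*>0$ and $(y^0,v^0)\in H^1\times L^2$. A motion $y\in L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;L^2)$ with $y(0)=y^0$ is a $c_*$-admissible weak solution of \eqref{elas} if there is a finite $\R^d$-valued measure $f$ on $[0,T)\times\Td$ with the following properties. For all $\varphi\in C^1_c([0,T)\times\Td)$,
\begin{equation}\label{weak}
\begin{aligned}
\iint\Pi^\mu\del_\mu\varphi\,dx\,dt+\int v^0\varphi(0)\,dx&=0,\\
\iint\cT^\mu_k\del_\mu\varphi\,dx\,dt+\int v^0\cdot\del_ky^0\,\varphi(0)\,dx&=-\int\varphi\,df_k ,
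\end{aligned}
\end{equation}
and for almost every $\tau\in(0,T)$,
\begin{equation}\label{energyineq}
E(\tau)+c_*|f|\big([0,\tau]\times\Td\big)\le E(0).
\end{equation}
Quantities at $t=0$ are computed from the data $(y^0,v^0)$.
\end{definition}

To interpret the definition, suppose that $y$ is piecewise smooth. By \eqref{jumpT}, a front with normal speed $\sigma$ and driving force $\phi=[W]-\langle W_F\rangle:[F]$ contributes $|\phi|$ per unit area and time to $|f|$, and it dissipates energy at the rate $\sigma\phi$. The class thus contains every piecewise smooth entropy solution whose fronts are either reversible or travel with speed at least $c_*$. Solutions with $f=0$ and $E(\tau)\le E(0)$ are admissible for every $c_*$; the solution $\bar y$ is one of them.

\begin{theorem}\label{thmuniq}
Let $W$ and $\bar y$ be as in Theorem \ref{thmcap}, and let $c_*>\max_\Gamma|V|$. There is a constant $C$ such that every $c_*$-admissible weak solution $y$ of \eqref{elas} satisfies
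\begin{equation}\label{stab0}
\cE(t)+\|(y-\bar y)(t)\|^2\le C\Big(\cE(0)+\|y^0-\bar y(0)\|^2\Big)\qquad\text{for a.e. }t\in(0,T),
\end{equation}
where $\cE$ is given by \eqref{defE} with $\eps=0$. In particular, if $y$ and $\bar y$ have the same data, then $y=\bar y$.
\end{theorem}

\begin{proof}
Take $b$ from Lemma \ref{lemA2} with $\eps=0$, and define $Z$, $Y$, $\Omega$ and $\cI$ as in Section \ref{sec3}. The fields $Z$ and $Y$ are Lipschitz, and no second derivatives are needed now. By \eqref{growth}, $\Pi^\mu$ and $\cT^\mu_k$ are integrable, so \eqref{weak} extends to Lipschitz test functions by mollification. We test with $Y$ and $Z^k$, multiplied by cut-offs in time that converge to the indicator function of $[0,\tau]$. For almost every $\tau$ this gives \eqref{balance}, with the integral of $\cC$ replaced by $\int_{[0,\tau]\times\Td}Z^kdf_k$. The identities \eqref{minors} and \eqref{Omega} hold at the present regularity. In place of \eqref{identity} we therefore have
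\[
\cI(\tau)-\cI(0)=\int_0^\tau\!\!\int R\,dx\,dt+E(\tau)-E(0)+\int_{[0,\tau]\times\Td}Z^k\,df_k .
\]
By \eqref{mult},
\[
|(Z^1,\dots,Z^d)|\le\max_{|s|\le r}|V|+CK(r+2L/\Lambda).
\]
In Lemma \ref{lemA1}, $r$ may be taken as small as we wish after $K$ is fixed. For small $r$ and large $\Lambda$ the right-hand side is less than $c_*$. Then \eqref{energyineq} yields \eqref{ineq} for almost every $\tau$, with $\cC=0$. The rest of the proof of Theorem \ref{thmcap} applies with $\eps=0$ and gives \eqref{stab0}.
\end{proof}

\section{Propagating twins in frame-indifferent materials}\label{sec6}

We show that the hypotheses are compatible with frame-indifference, and that they are met by solutions with curved interfaces. Let $m=d\ge2$, and set
\[
H=I-e_d\otimes e_d,\qquad \Xi=I-2e_d\otimes e_d,\qquad F^0_\pm=I\pm\gamma_0\,e_1\otimes e_d,\quad\gamma_0\neq0 .
\]
The set $\mathbb K=SO(d)F^0_+\cup SO(d)F^0_-$ describes two variants of martensite that are mirror twins \cite{BJ}. We assume that $W$ satisfies \eqref{growth}, vanishes on $\mathbb K$, and
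\begin{equation}\label{twowell}
W(OF)=W(F)=W(\Xi F\Xi)\quad\text{for }O\in SO(d),\qquad W(F)\ge c\dist^2(F,\mathbb K),\quad c>0 .
\end{equation}
An example is obtained by joining $\dist^2(F,\mathbb K)$, near $\mathbb K$, to $1+|F|^2$ with a cut-off that depends on $\dist(F,\mathbb K)$.

\begin{theorem}\label{thmex}
Let $W$ be as above, and let $\sigma\ne0$ be sufficiently small. Let $\psi(t,x')$ be real analytic near $t=0$ and periodic in $x'=(x_1,\dots,x_{d-1})$. For all sufficiently small $\delta$ there are $T>0$ and a solution $\bar y$ with a propagating reversible phase boundary, satisfying {\rm(H1)} and {\rm(H2)}, whose interface consists of the two surfaces
\[
\Gamma_\delta=\{x_d=\sigma t+\delta\psi(t,x')\}\qquad\text{and}\qquad\{x_d=\sigma t+\tfrac12\}.
\]
For $\delta=0$ one may take any $T$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} We find the two phases. For a small tension $\theta>0$ consider
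\[
\Psi(F)=W(F)-\theta\tr(FH)-\tfrac12\sigma^2|Fe_d|^2 .
\]
Let first $\sigma=0$. A global minimizer satisfies $\Psi(F)\le\Psi(F^0_+)$, hence $\tr(FH)\ge d-1$, and it approaches $\mathbb K$ as $\theta\to0$. On $\mathbb K$ we have $\tr(OF^0_\pm H)=\tr(OH)\le d-1$, with equality only for $O=I$. So global minimizers approach $F^0_\pm$.

Near $F^0_\pm$ use the coordinates $F=\exp(\omega)(I+\Sigma)F_\pm^0$, with $\omega$ skew and $\Sigma$ symmetric. The energy $W$ depends only on $\Sigma$, with positive definite Hessian. The Hessian of $-\tr(FH)$ in $\omega$ at the origin is $|\omega H|^2$, which is positive definite on skew matrices. The mixed derivatives of $\Psi$ are $O(\theta)$. For small $\theta$, the Hessian of $\Psi$ in these coordinates is thus positive definite on a neighbourhood independent of $\theta$. Since $\Psi(\Xi F\Xi)=\Psi(F)$, there are exactly two global minimizers, $F_+$ and $F_-=\Xi F_+\Xi$, and both are non-degenerate. We fix $\theta$. The same conclusion then holds for small $\sigma$.

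Stationarity under $F\mapsto\exp(\omega)F$ shows that $F_+H$ is symmetric, so $e_d^TF_+H=0$. Hence
\[
F_+-F_-=a_0\otimes e_d,\qquad a_0=2HF_+e_d\ne0 .
\]

\textbf{Step 2.} Let $\phi(0)=0$, and let $\phi'$ be $1$-periodic, equal to $1$ on $(0,\frac12)$ and to $0$ on $(\frac12,1)$. Consider the laminate
\[
\bar y=F_-x+a_0\,\phi(x_d-\sigma t).
\]
Here $[v]=-\sigma a_0$, and $\Psi_F(F_\pm)=0$ gives $[W_F]=\sigma^2a_0\otimes e_d$. So the Rankine--Hugoniot condition holds, and $V=\sigma e_d$. With $N=0$, the function in (H2) is $\Phi=\Psi-\min\Psi$. The equality $\Phi(F_-)=0$ is \eqref{maxwell}, and (H2) follows from Step 1. Finally,
\[
W(F|F_\pm)=\Phi(F)+\tfrac12\sigma^2|(F-F_\pm)e_d|^2\ge c_0|F-F_\pm|^2,
\]
because $\sigma a_0\ne0$. This is (H1), and it settles the case $\delta=0$.

\textbf{Step 3.} On $\Gamma_\delta$ let $n=D(x_d-\sigma t-\delta\psi)$. We prescribe there the Cauchy data
\[
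y_\pm=F_-x,\qquad Dy_\pm=(0,F_-)+\xi_\pm\otimes n,
\]
with $\xi_+$ near $a_0$ and $\xi_-$ near $0$. In terms of $l(\xi)=\cL\big((0,F_-)+\xi\otimes n\big)$, the jump conditions read
\[
l'(\xi_+)=l'(\xi_-)=:j,\qquad l(\xi_+)-j\cdot\xi_+=l(\xi_-)-j\cdot\xi_- .
\]
For $\delta=0$, the matrix $l''$ is negative definite at $a_0$ and at $0$, by Step 1. Hence $\xi_\pm$ are analytic functions of $(j,n)$. The remaining scalar equation has gradient $\xi_--\xi_+\neq0$ in $j$. Varying $j$ in the direction $a_0$, we solve it analytically in $n$.

The invertibility of $l''$ also means that $\Gamma_\delta$ is non-characteristic. We apply the Cauchy--Kovalevskaya theorem, with $\delta$ as an additional variable. It gives analytic solutions $y_\pm$ of \eqref{elas} in a neighbourhood of $\{t=0,\,x_d=0\}$ that is independent of small $\delta$. They differ by $O(\delta)$ from the two affine motions of Step 2.

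Using a cut-off in $x_d$, join their data at $t=0$ to those of the affine motions, so that the data are affine for $|x_d|\ge\frac18$. Since $W_{FF}(F_\pm)>0$, system \eqref{elas} is symmetric hyperbolic near $F_\pm$. The new data therefore launch smooth solutions for a short time \cite[Ch.~V]{DafBook}. By finite speed of propagation, these agree with the analytic solutions near $\Gamma_\delta$ and with the affine ones near $x_d=\pm\frac12$. We use $y_+$ between $\Gamma_\delta$ and $x_d=\sigma t+\frac12$, use $y_-$ between $x_d=\sigma t-\frac12$ and $\Gamma_\delta$, and extend in $x_d$ in the same way as the laminate. Hypotheses (H1) and (H2) hold for small $\delta$ and $T$ by Lemma \ref{lemN}.
\end{proof}

\appendix
\section{Auxiliary estimates and the construction of the shift}\label{AppA}

The first lemma is pointwise. In it $(t,x)\notin\Gamma$ and $b$, $q$, $Q$ are independent variables, and $\one$, $\rho$, $e$ are the functions of $(t,x,Q)$ defined in Section \ref{sec4}. Let $I_0$ be the value of $J^0+N(Q')$ at $b=0$. Then $I_0=(1-\chi)I_1+\chi I_2$, where
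\begin{align*}
I_1&=\tfrac12|Q_0|^2+W(F|\bar F)+N_1(Q'),\\
I_2&=\tfrac12|QX|^2+W(F|\bar F)-\tfrac12|Q'V|^2+N_2(Q')+\kappa|s|\,Q_0\cdot Q\nu .
\end{align*}

\begin{lemma}\label{lemA1}
There is $K>0$ such that, for every sufficiently small $r$ and every $L$, there are $c,C>0$ for which
\begin{gather}
c\,e\le I_0\le C\,e,\label{b1}\\
|J^0+N(Q')-I_0|\le C|b|\,(\rho+e+|b|),\label{b2}\\
|R|\le C\big(e+|q-\one q_*|^2+b^2+|b|\one\big),\label{b3}
\end{gather}
whenever $|b|\le1$ and $|q|\le L$.
\end{lemma}

\begin{proof}
For a point of $U$, its foot is the point of $\Gamma$ on the same flow line of $\nu$, approached from the same side. The two points are at distance $O(|s|)$.

\textbf{Step 1.} We prove the lower bound in \eqref{b1}. On $\Gamma$, (H2) and $Q_*X=0$ give $I_2\ge c_1\rho^2$. For small $|s|$ and fixed $Q$, the value of $\rho^2$ at the foot is at least $\frac14\rho^2-C|s|\one$. By \eqref{quad}, the first four terms of $I_2$ differ from their values at the foot by at most $C|s||Q|^2$. Since $|Q|^2\le2\rho^2+C\one$, we get
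\[
I_2-\kappa|s|\,Q_0\cdot Q\nu\ge\tfrac{c_1}4\rho^2-C_1|s|(\rho^2+\one).
\]
At $Q=Q_*$ we have $Q_0\cdot Q\nu=\beta$. Hence, by Young's inequality,
\[
\kappa\,Q_0\cdot Q\nu\ge\tfrac12K|\beta|\one-C_2K\rho^2 .
\]
The constants $c_1$, $C_1$, $C_2$ do not depend on $K$ or $r$. Choose $K$ with $\frac12K\min_U|\beta|\ge C_1+1$, and then $r$ with $(C_1+C_2K)r\le c_1/8$. It follows that $I_2\ge\frac{c_1}8\rho^2+|s|\one$ for $|s|\le r$. For $|s|\ge r/2$, (H1) and \eqref{equiv} give $I_1\ge c|Q|^2\ge c'e$.

\textbf{Step 2.} We prove the upper bounds. The function $J^0$ is a quadratic polynomial in $b$. From \eqref{growth}, \eqref{quad}, \eqref{defI} and \eqref{defR} we have everywhere
\[
|I_0|\le C|Q|^2,\quad\Big|\frac{\del J^0}{\del b}\Big|\le C(|Q|+|Q|^2),\quad\Big|\frac{\del^2J^0}{\del b^2}\Big|\le C|Q|,\quad|R|\le C|Q|(|Q|+|q|+|b|).
\]
Outside $\cW$ we have $|Q|=\rho$, and these imply the claims. On the part of $\cW$ where $\rho\ge1$ or $|s|\ge r/2$ we have $1+|Q|^2\le Ce$, and they imply the claims again.

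On the rest of $\cW$ all variables are bounded, and we use Taylor's formula around the foot, at $b=0$, $q=q_*$, $Q=Q_*$. There $I_0$ vanishes with its gradient in $Q$, by (H2). Together with Lemma \ref{lemkey}, this gives
\[
|I_0|\le C(|s|+\rho^2),\qquad\Big|\frac{\del J^0}{\del b}\Big|\le C(|s|+|b|+\rho),\qquad|R|\le C\big(|s|+|b|+\rho^2+|q-q_*|^2\big),
\]
which completes the proof.
\end{proof}

Next we construct $b$. The equation satisfied by $y$ plays no role here.

\begin{lemma}\label{lemA2}
There are $\Lambda_0\ge1$, $L$ and $C$, depending only on $\bar y$, $T$ and the choices made in Section \ref{sec2}, with the following property. Let $\Lambda\ge\Lambda_0$, $w=\exp(-\Lambda t)$ and $0\le\eps\le1/\Lambda$. Let $y\in L^\infty(H^1)\cap W^{1,\infty}(L^2)$, with $y\in L^\infty(H^2)$ if $\eps>0$, and put $S=\int_0^Tw\,\cE\,dt$. Then
\begin{equation}\label{ubound}
\Lambda\sup_tw\|u\|^2+\Lambda^2\int_0^Tw\|u\|^2dt\le CS+C\Lambda\|u(0)\|^2 .
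\end{equation}
Moreover, there is a function $b$ such that, with $h=|s|+2b$,
\[
|b|\le L/\Lambda,\qquad|Db|\le L,\qquad\eps|\nabla^2h|\le L,
\]
and such that the quantity
\begin{equation}\label{defB}
\cB:=\int_0^T\!\!\int w\,\big(|Db-\one q_*|^2+\Lambda^2b^2+\eps^2|\nabla^2h|^2\big)\,dx\,dt
\end{equation}
satisfies
\begin{equation}\label{Best}
\cB+\Lambda\sup_tw\|b\|^2\le CS+C\Lambda\big(\|u(0)\|^2+\eps^2\big).
\end{equation}
For $\eps=0$ the terms containing $\nabla^2h$ are omitted.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Since $Q_*X=0$ in $U$, we have $|\del_Xu|=|QX|\le C\rho$ everywhere. Hence
\[
\frac d{dt}\|u\|^2=\int2u\cdot\del_Xu+|u|^2\dv X\,dx\le\Big(C+\frac\Lambda4\Big)\|u\|^2+\frac C\Lambda\|\rho\|^2 .
\]
Multiplying by $\Lambda w$ and integrating gives \eqref{ubound} for large $\Lambda_0$. In particular, the function $\vartheta=\rho+\Lambda|u|$ satisfies
\begin{equation}\label{theta}
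\iint w\,\vartheta^2\le CS+C\Lambda\|u(0)\|^2 .
\end{equation}

\textbf{Step 2.} Choose a smooth field $\alpha$ on $[0,T]\times\Td$ with $\alpha\cdot a=1$ on $U$. Let $\zeta=\alpha\cdot u$, and let $\zeta_1$ be $\zeta$ truncated at the levels $\pm1/\Lambda$. We have $D\zeta-\one q_*=\alpha\cdot(Q-\one Q_*)+D\alpha\cdot u$. Where $|\zeta|>1/\Lambda$, the function $\vartheta$ is bounded below by a positive constant. Therefore
\begin{equation}\label{zeta}
|D\zeta-\one q_*|+|D\zeta_1-\one q_*|+\Lambda|\zeta_1|\le C\vartheta .
\end{equation}

Extend $\zeta_1$, $\vartheta$ and $w$ as even, $2T$-periodic functions of $t$. Let $\mathcal M$ be the space-time maximal operator over balls of radius at most $2/\Lambda$. On each such ball $w$ varies by at most a fixed factor. The Hardy--Littlewood theorem, applied to $w^{1/2}\vartheta$, thus gives
\begin{equation}\label{bad}
\iint_{\{\mathcal M\vartheta>1\}}w\le\iint w\,(\mathcal M\vartheta)^2\le C\iint w\,\vartheta^2,
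\end{equation}
with $C$ independent of $\Lambda$. Let $\mathcal G$ be the set of Lebesgue points of $\zeta_1$ at which $\mathcal M\vartheta\le1$. By \eqref{zeta}, $\mathcal M|D\zeta_1|\le C$ on $\mathcal G$. For $z,z'\in\mathcal G$ with $|z-z'|\le1/\Lambda$, the standard pointwise inequality for Sobolev functions (see \cite{AF}) gives
\[
|\zeta_1(z)-\zeta_1(z')|\le C|z-z'|\big(\mathcal M|D\zeta_1|(z)+\mathcal M|D\zeta_1|(z')\big)\le C|z-z'| .
\]
For more distant points the same bound follows from $|\zeta_1|\le1/\Lambda$. Hence $\zeta_1|_{\mathcal G}$ has an extension $b_0$ with $|Db_0|\le C$ and $|b_0|\le1/\Lambda$. Almost everywhere on $\mathcal G$ we have $Db_0=D\zeta_1$. Using \eqref{zeta} on $\mathcal G$ and \eqref{bad} on its complement, we get
\begin{equation}\label{b0}
\iint w\,\big(|Db_0-\one q_*|^2+\Lambda^2b_0^2\big)\le C\iint w\,\vartheta^2 .
\end{equation}
If $\eps=0$, we take $b=b_0$.

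\textbf{Step 3.} Let $\eps>0$, and let $\eta_\eps$ be a standard mollifier in $x$. Put
\[
h_0=|s|+2b_0,\qquad h=\eta_\eps*h_0,\qquad b=b_0+\tfrac12(h-h_0).
\]
Then $|h-h_0|\le C\eps$ and $|Dh|+\eps|\nabla^2h|\le C$, which gives the pointwise bounds. Set
\[
\Theta(t)=\|Db_0-\one q_*\|+\|\vartheta\|+\eps\|\Delta y\|+\eps .
\]
By \eqref{kink}, the function
\[
h_1:=|s|+2\zeta=2\alpha\cdot(y-y_c)+(1-\alpha\cdot a)|s|
\]
has no kink on $\Gamma$, and $\eps\|\nabla^2h_1\|\le C\Theta$. Also $\|\nabla(h_0-h_1)\|\le C\Theta$, by \eqref{zeta}. Splitting $h_0=h_1+(h_0-h_1)$, we obtain
\[
\|\nabla(h-h_0)\|+\eps\|\nabla^2h\|\le C\eps\|\nabla^2h_1\|+C\|\nabla(h_0-h_1)\|\le C\Theta .
\]

For the time derivative we differentiate along $X$. Since $\nabla h_0$ is bounded, $\del_Xh=\eta_\eps*\del_Xh_0+O(\eps)$. Here $\del_Xh_0=\del_X|s|+2\del_Xb_0$. The first term is smooth, because it vanishes on $U$. For the second, $q_*\cdot X=0$ on $U$ gives $\|\del_Xb_0\|\le C\Theta$. Thus $\|\del_X(h-h_0)\|\le C\Theta$, and so $\|D(h-h_0)\|\le C\Theta$. Together with \eqref{theta}, \eqref{b0} and $\int_0^Tw\,dt\le1/\Lambda$, this proves the bound on $\cB$ in \eqref{Best}.

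\textbf{Step 4.} In both cases $|\del_Xb|\le C|Db-\one q_*|$. As in Step 1, the function $\varphi(t)=w\|b\|^2$ satisfies $|\varphi'|\le Cw(\Lambda\|b\|^2+\|b\|\,\|\del_Xb\|)$. Hence
\[
\sup_t\varphi\le\frac1T\int_0^T\varphi\,dt+\int_0^T|\varphi'|\,dt\le\frac C\Lambda\,\cB,
\]
and \eqref{Best} follows.
\end{proof}

\begin{lemma}\label{lemA3}
For every Lipschitz function $b$ and almost every $t$,
\[
\int|b|\one\,dx\le C\int b^2+|Db-\one q_*|^2+|s|\one\,dx .
\]
\end{lemma}

\begin{proof}
Parametrize a flow line of $\nu$ in $U$ by $s\in[-r_0,r_0]$, and let $A$ be the set of parameters that correspond to points of $\cW$. On almost every such line,
\[
\sup|b|\le C\int|b|+|\del_\nu b|\,ds\le C|A|+C\Big(\int b^2+|Db-\one q_*|^2\,ds\Big)^{1/2}.
\]
Now use $\int_A|b|\,ds\le|A|\sup|b|$, Young's inequality and \eqref{bath}, and integrate over the lines.
\end{proof}

\end{document}
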